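# Categorification of the coideal structure of quasi-split iquantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the tensor product of an arbitrary 2-representation of a 2-iquantum group with an arbitrary 2-representation of the corresponding 2-quantum group, in quasi-split symmetric types. This categorifies the coideal structure of the quantum symmetric pair, with no localization and no finiteness or integrability hypothesis.

## 1. Introduction

A quantum symmetric pair consists of a quantum group $\mathrm U$ and a subalgebra $\mathrm U^\imath$ with $\Delta(\mathrm U^\imath)\subset \mathrm U^\imath\otimes \mathrm U$. The first algebra was categorified by the 2-quantum group $\mathfrak U$ of Khovanov–Lauda [KL] and Rouquier [R]. In quasi-split symmetric types, the second was categorified by the 2-iquantum group $\mathfrak U^\imath$ of Brundan, Wang and Webster [BWW]. The relation between the two is lifted in [BWW] by 2-functors $\Xi^\imath$ and $\Xi$, which correspond to the embedding and the comultiplication. These take values in localizations, and apply only when certain sums and differences of dots are invertible. In particular, they do not apply when the dots are nilpotent.

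In this paper we remove the localization and categorify the whole coaction $\mathrm U^\imath\to \mathrm U^\imath\otimes\mathrm U$.

For pairs of diagonal type, this is the problem of tensoring 2-representations, which goes back to Crane and Frenkel [CF]. Webster [W1] categorified tensor products of simple modules. Losev and Webster [LW, §3.2] proposed axioms for a product of arbitrary 2-representations and left its existence open. Rouquier has announced an $A_\infty$ construction and conjectured that it has an abelian model. McMillan [M] found such a model for $\mathfrak{sl}_2$ when one factor is the vector representation; see also [ER]. A general formalism for comonoidal additive 2-categories is developed in [MT].

The coaction is given on generators by
$$\Delta(b_i)=q^{\varsigma_i}k_{\tau i}k_i^{-1}\otimes e_{\tau i}k_i^{-1}\;+\;b_i\otimes k_i^{-1}\;+\;1\otimes f_i. \tag{1.1}$$
Let $\mathcal M$ and $\mathcal W$ be 2-representations of $\mathfrak U^\imath$ and $\mathfrak U$. The three terms of (1.1) lift to functors $\mathsf E_i,\mathsf B_i,\mathsf F_i$ on the external product $\mathcal M\boxtimes\mathcal W$. We define an object of $\mathcal M\otimes\mathcal W$ to be a functor $L$ from $\mathfrak U^\imath$ to $\mathcal M\boxtimes\mathcal W$, together with filtrations of $L(B_iB)$ whose sections are $\mathsf E_iL(B)$, $\mathsf B_iL(B)$ and $\mathsf F_iL(B)$, subject to four axioms. Then $\mathfrak U^\imath$ acts strictly, by right translation. The difficulty is to show that this category has the correct size.

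Our main results are as follows.

- **Theorem 3.5.** The localized coaction is isomorphic to a functor $\Lambda$ with no denominators.
- **Theorem 4.4.** For arbitrary $\mathcal M$ and $\mathcal W$, the exact category $\mathcal M\otimes\mathcal W$ is stratified by the weight categories of $\mathcal M\boxtimes\mathcal W$. The functor $B_i$ acts on standard objects according to (1.1), and the product has a universal property.
- **Theorem 5.1.** If both factors have finite weight categories and $\mathcal W$ is bounded below, there are enough projectives. This gives additive and abelian models.
- **Corollaries 5.2 and 5.3.** Every 2-representation of $\mathfrak U$ can be restricted to $\mathfrak U^\imath$, and any two 2-representations of $\mathfrak U$ can be tensored.

The main tool is a lattice inside the localized coaction. The restrictions of cups, caps and crossings to the middle term $\mathsf B_i$ have poles. A residue calculation (Lemma 3.1) recovers the unlocalized generators from them by integral formulas, and a dimension count then determines the lattice. The localized comultiplication and its internal bubbles come from [BSW, W2, BWW]. Our three-step filtration is an analog of the cone in Rouquier's construction, as described in [M].

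We do not prove that the product is associative, and we do not compare it with Rouquier's unpublished construction.

*Conventions.* The ground field $\Bbbk$ is algebraically closed of characteristic $\ne2$. The index set $I$ is finite, the simple roots are linearly independent, the Cartan matrix is symmetric, and $Q_{i,j}(x,y)=t_{i,j}(x-y)^{-a_{i,j}}$ for $i\neq j$. The remaining data are as in [BWW, §§3.1–3.2]. Categories are graded, with upward shift $q$, and $\operatorname{Hom}$ and $\operatorname{Ext}$ are summed over shifts. For a Laurent series $f$ in $u^{-1}$, we write $f=f_{\ge0}+f_{<0}$ with $f_{\geq 0}$ its polynomial part.

## 2. Reminders and the localized coaction

### 2.1. The 2-categories $\mathfrak U^\imath$ and $\mathfrak U$

The 2-category $\mathfrak U^\imath$ has objects $X^\imath$ and generating 1-morphisms $B_i$. Its 2-morphisms are generated by dots, bubbles and
$$\psi:B_iB_j\to B_jB_i,\qquad \cap:B_{\tau j}B_j\to\mathbb 1,\qquad \cup:\mathbb 1\to B_jB_{\tau j}.$$
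Throughout, $s$ denotes a dot at the top left endpoint of such a diagram and $t$ a dot at its bottom right endpoint. Both lie on strings labelled $j$. Cups and caps satisfy the zig-zag relations, a rotated crossing is a unit multiple of a crossing, and
$$s\psi-\psi t=\delta_{i,j}-\delta_{i,\tau j}\cup\cap. \tag{2.1}$$

We use the basis theorems [BWW, Theorems 5.6 and 5.10]. Choose one reduced diagram for each matching of boundary points. These diagrams, with dots added at one point of each string, form a basis of the 2-morphism space over the polynomial algebra of bubbles on the right. For $\mathfrak U^\imath$ we denote this algebra by $\mathrm R^\imath$.

In $\mathfrak U$ there are rightward and leftward caps and cups
$$\cap^r:E_jF_j\to\mathbb 1,\quad \cup^r:\mathbb 1\to F_jE_j,\quad \cap^l:F_jE_j\to\mathbb 1,\quad \cup^l:\mathbb 1\to E_jF_j,$$
and the rightward crossing $\sigma:E_iF_j\to F_jE_i$. Let $\beta_j(u)$ be the clockwise bubble series, including fake bubbles. The bubble and curl relations [BWW, §2.3] say that
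$$\cap^r\tfrac1{u-t}\cup^l=(\beta_j)_{<0},\qquad \cap^l\tfrac1{u-s}\cup^r=(\beta_j^{-1})_{<0}, \tag{2.2}$$
$$\sigma\cup^l=-(\beta_j)_{\ge0}(s)\cup^r,\qquad \cap^l\tfrac1{u-s}\sigma=\big(\beta_j^{-1}\cap^r\tfrac1{u-t}\big)_{<0}. \tag{2.3}$$
The inversion relations have the following consequence, in every weight:

(2.4) *The crossing $\sigma$, together with finitely many dotted cups $\cup^r$ if $i=j$, is a split epimorphism onto $F_jE_i$.*

### 2.2. The external product

Let $\mathfrak A=\mathfrak U^\imath\boxtimes\mathfrak U$. Its objects are pairs $(\lambda,\nu)\in X^\imath\times X$, and its 2-morphism spaces are tensor products. On the weight $(\lambda,\nu)$, put
$$\mathsf E_i=q^{\varsigma_i-\lambda_i-h_i(\nu)}\,\mathbb 1\boxtimes E_{\tau i},\qquad \mathsf B_i=q^{-h_i(\nu)}B_i\boxtimes\mathbb 1,\qquad \mathsf F_i=\mathbb 1\boxtimes F_i .$$
The *dot* on $\mathsf E_i$ means minus the dot of $\mathfrak U$. We write $\psi',\cap',\cup'$ for the generators of the first factor. The canonical isomorphisms commuting the two factors are called *swaps*, and are usually suppressed. We order the letters by $\mathsf E<\mathsf B<\mathsf F$, and words in them lexicographically.

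### 2.3. The localized coaction

Let $\hbar$ be a variable of degree 2. Put $\hbar_1=\hbar$ and $\hbar_2=c\hbar$ for some $c\in\Bbbk\setminus\{0,\pm1\}$. Let $\mathfrak K$ be the additive envelope of $\mathfrak U\boxtimes\mathfrak U$, enlarged so that a 2-morphism of degree $n$ is a formal sum $\sum_mf_m\hbar^{-m}$ with $\deg f_m=n+2m$.

Adding a constant to all dots is an automorphism of $\mathfrak U$ [BWW, proof of Theorem 5.10]. We embed $\mathfrak U\boxtimes\mathfrak U$ in $\mathfrak K$ by adding $\hbar_1$ to the dots of the first factor and $\hbar_2$ to those of the second. Everything inverted in [BWW, §4] then has a non-zero constant term, so it is invertible in $\mathfrak K$.

After lifting the rightmost iweight to $X$, [BWW, Theorems 4.1 and 4.2] therefore give
$$\Xi^\imath\boxtimes\mathrm{id}:\mathfrak A\to\mathfrak K,\qquad \Xi\circ\Xi^\imath:\mathfrak U^\imath\to\mathfrak K .$$
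The proof of [BWW, Theorem 5.10] shows that the first of these is faithful. We use it to regard $\mathfrak A$ as lying in $\mathfrak K$.

The constant term of the dot is $-\hbar_2$ on $\mathsf E_i$, is $\hbar_2$ on $\mathsf F_i$, and is $\mp\hbar_1$ on the two summands of $\mathsf B_i$. From now on $\beta_j$ refers to the second factor, so $\beta_j^{\pm1}$ are Laurent series in $(u-\hbar_2)^{-1}$. Modulo 2-morphisms of $\mathfrak U\boxtimes\mathfrak U$ of large degree, all the series in $u$ that we meet are rational functions. We may thus speak of their poles, and evaluate them at a dot whose constant term is not a pole. The internal bubbles of [BWW] are evaluations of this kind.

**Proposition 2.1.** *There are homomorphisms $g_j:X\to\Bbbk^\times$ and a graded 2-functor $V\cong\Xi\circ\Xi^\imath$, with $V(B_i)=\mathsf E_i\oplus\mathsf B_i\oplus\mathsf F_i$, such that the following hold. Put $\gamma_j=\beta_j/g_j(\nu)$.*

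1. *Dots act diagonally, as dots. A bubble generating function of $\mathfrak U^\imath$ maps to the same function in the first factor of $\mathfrak A$, multiplied by an invertible series in the bubbles of the second factor.*
2. *The entries of $V(\cap)$ on $\mathsf{EF}$ and $\mathsf{BB}$ are $\cap^r$ and $\cap'\gamma_j(t)$. The entries of $V(\cup)$ on $\mathsf{FE}$ and $\mathsf{BB}$ are $\cup^r$ and $\gamma_j(s)^{-1}\cup'$.*
3. *For $\mathsf{XY}=\mathsf{EE},\mathsf{EB},\mathsf{EF},\mathsf{BF},\mathsf{FF}$, the entry $\psi_{\mathsf{XY}}:\mathsf{XY}\to\mathsf{YX}$ of $V(\psi)$ is a unit multiple of the upward crossing, the swap, $\sigma$, the swap, and the downward crossing, respectively. If $i=\tau j$ then $\psi_{\mathsf{EF}}=-\sigma$.*
4. *The entry $\mathsf{BB}\to\mathsf{BB}$ of $V(\psi)$ is*
$$\psi'+\delta_{i,\tau j}\,\frac{\gamma_j(s)-\gamma_j(t)}{\gamma_j(s)(s-t)}\cup'\cap'.$$

The proof is in Appendix A. Since 2-morphisms preserve weights, every entry of $V(\phi)$ preserves the number of $\mathsf E$'s minus the number of $\mathsf F$'s. We will write $\phi$ for $V(\phi)$.

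## 3. An integral form for the coaction

Fix $(\lambda,\nu)$ and a lift of $\lambda$. All 1-morphisms in this section have this source.

### 3.1. Leading terms

An *element* of a 1-morphism $Z$ of $\mathfrak K$ is a 2-morphism $G\to Z$ with $G$ in $\mathfrak A$. An element $z$ of $V(B_{\mathbf i}B)$ has components $z_\epsilon$ in $\epsilon V(B)$, where $\epsilon$ runs over the words in $\mathsf E,\mathsf B,\mathsf F$ with subscripts $\mathbf i$. Write $z\le\epsilon$ if all larger components vanish.

For a function $f(u)$ whose values are elements of $V(B)$, let $\cup[f]$ be the result of applying $\cup$ and substituting $s$ for $u$. Define $\cup^r[f]$ and $\cup'[f]$ in the same way.

**Lemma 3.1.** *The following hold for elements $y$ of $V(B)$ and $z$ of $V(B_iB_jB)$.*

(T1) *Dots preserve the filtration and act on leading terms as dots. Bubbles to the left of $B$ act as in Proposition 2.1(1).*

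(T2) *For $\mathsf{XY}$ as in Proposition 2.1(3), if $z\le\mathsf{XY}$ then $\psi z\le\mathsf{YX}$ and $(\psi z)_{\mathsf{YX}}=\psi_{\mathsf{XY}}z_{\mathsf{XY}}$.*

(T3) *If $i=\tau j$ and $z\le\mathsf{EF}$, then $\cap z=\cap^rz_{\mathsf{EF}}$. Also $\cup y\le\mathsf{FE}$ and $(\cup y)_{\mathsf{FE}}=\cup^ry$.*

(T4) *Let $p$ be a polynomial with coefficients in $V(B)$, with $p=0$ if $i\ne\tau j$. Suppose that $z\le\mathsf{BB}$ and $w:=\psi z+\cup[p]\le\mathsf{BB}$. If $i\ne\tau j$, then $w_{\mathsf{BB}}=\psi'z_{\mathsf{BB}}$. If $i=\tau j$, then*
$$w_{\mathsf{BB}}=\psi'z_{\mathsf{BB}}+\cup'[\pi_{\ge0}],\qquad \cap'\tfrac1{u-t}z_{\mathsf{BB}}=-\pi_{<0},\qquad\text{where }\ \pi=\gamma_j^{-1}\big(p-\cap\tfrac1{u-t}z\big).$$

Only leading terms occur in these statements. Moreover $\gamma_j^{-1}$ is expanded at $u=\infty$, where its coefficients lie in $\mathfrak A$. Thus (T1)–(T4) involve no denominators.

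*Proof.* The first three statements follow from Proposition 2.1 and the remark after it.

On the entries $\mathsf{EF}\to\mathsf{BB}$ and $\mathsf{BB}\to\mathsf{FE}$, the difference $s-t$ is invertible. By (2.1), these entries of $\psi$ are those of $-\delta_{i,\tau j}(s-t)^{-1}\cup\cap$. This proves (T4) for $i\ne\tau j$.

Now let $i=\tau j$, and put
$$\rho_1=\cap^r\tfrac1{u-t}z_{\mathsf{EF}},\qquad \rho_2=\cap'\tfrac{\gamma_j(t)}{u-t}z_{\mathsf{BB}},\qquad \rho'=\cap'\tfrac1{u-t}z_{\mathsf{BB}}.$$
Then $\pi=(p-\rho_1-\rho_2)/\gamma_j$. The only finite pole of $\rho_1$ and of $\gamma_j^{\pm1}$ is $\hbar_2$, while the poles of $\rho_2$ and $\rho'$ are at $\pm\hbar_1$. Adding up entries gives
$$w_{\mathsf{FE}}=-\sigma z_{\mathsf{EF}}+\cup^r[p-\rho_2],\qquad w_{\mathsf{BB}}=\psi'z_{\mathsf{BB}}+\cup'[\rho'+\pi].$$
By (2.2) and (2.3), $\cap^l\frac1{u-s}w_{\mathsf{FE}}$ is the principal part at $\hbar_2$ of $(p-\rho_1-\rho_2)/\beta_j$. As $w_{\mathsf{FE}}=0$, the function $\rho'+\pi$ is regular at $\hbar_2$. It is also regular at $\pm\hbar_1$, because
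$$\rho'-\rho_2/\gamma_j=\cap'\frac{\gamma_j(u)-\gamma_j(t)}{\gamma_j(u)(u-t)}z_{\mathsf{BB}}.$$
So $\rho'+\pi$ is a polynomial. Since $\rho'$ vanishes at infinity, we get $\rho'+\pi=\pi_{\ge0}$ and $\rho'=-\pi_{<0}$. ∎

### 3.2. Stable families

In this subsection and the next, elements have source $\mathbb 1\boxtimes Y$, which we abbreviate to $Y$.

Fix a 1-morphism $G$ of $\mathfrak A$. A *stable family* $P$ assigns to each $B$ a graded subspace $P(B)$ of elements of $GV(B)$. It must be closed under precomposition by $\mathfrak U$, and under the 2-morphisms of $\mathfrak U^\imath$ acting on $B$. By (T1) and induction on degree, it is then closed under bubbles of the first factor placed between $G$ and $V(B)$.

For a word $\epsilon$ with subscripts $\mathbf i$, the formula
$$\operatorname{gr}_\epsilon P(B)=\{z_\epsilon\mid z\in P(B_{\mathbf i}B),\ z\le\epsilon\}$$
defines another stable family. We write $\mathsf E_iP$ and $\mathsf F_iP$ for the families of elements whose mates under adjunction lie in $P$. From (T2) and (T3),
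$$\psi_{\mathsf{XY}}\operatorname{gr}_{\mathsf{XY}}P\subset\operatorname{gr}_{\mathsf{YX}}P,\qquad \cup^rP\subset\operatorname{gr}_{\mathsf{FE}}P,\qquad \cap^r\operatorname{gr}_{\mathsf{EF}}P\subset P. \tag{3.1}$$
These maps do not involve the strings of $B$, so the inclusions persist after taking further leading terms. The same is true in the next lemma.

**Lemma 3.2.** *Suppose that $\operatorname{gr}_{\mathsf{EF}}P(B)\supset\mathsf{EF}P(B)$ and $\operatorname{gr}_{\mathsf{FE}}P(B)\subset\mathsf{FE}P(B)$, for all subscripts. Then, at $B$,*
$$\cup'P\subset\operatorname{gr}_{\mathsf{BB}}P,\qquad \psi'\operatorname{gr}_{\mathsf{BB}}P\subset\operatorname{gr}_{\mathsf{BB}}P,\qquad \cap'\operatorname{gr}_{\mathsf{BB}}P\subset P.$$

*Proof.* For $y\in P(B)$, choose $z\le\mathsf{EF}$ in $P$ with $z_{\mathsf{EF}}=\cup^ly$, and put $p=-(\beta_j)_{\ge0}\,y$. By (2.3), $w=\psi z+\cup[p]$ satisfies $w\le\mathsf{BB}$. By (2.2), $\pi=-g_j(\nu)y$. Thus $w_{\mathsf{BB}}=-g_j(\nu)\cup'y$, which gives the first inclusion.

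Next take any $z\le\mathsf{BB}$ in $P$. Applying (T2) with $\mathsf{XY}=\mathsf{BF}$ shows that $\psi z\le\mathsf{FE}$. By the hypothesis and (2.4),
$$(\psi z)_{\mathsf{FE}}=\psi_{\mathsf{EF}}y_1-\cup^r[p]$$
for some $y_1\in\mathsf{EF}P(B)$ and $p\in P(B)[u]$. Subtract from $z$ an element $\le\mathsf{EF}$ of $P$ with leading term $y_1$. This does not change $z_{\mathsf{BB}}$, and now (T4) applies. The coefficients of $\pi$ lie in $P(B)$, so the other two inclusions follow. ∎

### 3.3. The lattice

Let $N(B)$ be the span of the composites
$$Y\xrightarrow{\ y\ }\mathsf E_{\mathbf j}\mathsf F_{\mathbf k}\hookrightarrow V(B_{\mathbf j}B_{\mathbf k})\xrightarrow{\ \phi\ }V(B),$$
where $y$ is in $\mathfrak U$ and $\phi$ is in $\mathfrak U^\imath$. This is a stable family. It is a quotient of the space $\tilde N(B)$ spanned by tensors $\phi\otimes y$, modulo the following relations.

- (N1) A dot or crossing within $B_{\mathbf j}$, or within $B_{\mathbf k}$, moves across the tensor sign as in Proposition 2.1.
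- (N2) A cap on two adjacent strings within $B_{\mathbf j}$, or within $B_{\mathbf k}$, gives zero.
- (N3) A cap on the last string of $B_{\mathbf j}$ and the first string of $B_{\mathbf k}$ moves across the tensor sign and becomes $\cap^r$.

**Lemma 3.3.** *We have $\dim_q\tilde N(B_{\mathbf i})(Y)\le\sum_\epsilon\dim_q\operatorname{Hom}_{\mathfrak A}(Y,\epsilon)$, summing over the words $\epsilon$ with subscripts $\mathbf i$.*

*Proof.* We may take $\phi$ to be a basis diagram. Suppose its matching has a cap, and choose a cap with no other nested inside it. We may choose the representative so that it begins with dots and crossings within $B_{\mathbf j}$ and within $B_{\mathbf k}$, followed by this cap on adjacent strings. The relations then kill $\phi\otimes y$ or shorten $\mathbf j$ and $\mathbf k$.

So $\tilde N(B_{\mathbf i})$ is spanned by the tensors in which $\phi$ is $D\circ W$ times a monomial in $\mathrm R^\imath$. Here $W:B_{\mathbf j}B_{\mathbf k}\to B_{\mathbf m}$ is a shuffle. The *cup diagram* $D:B_{\mathbf m}\to B_{\mathbf i}$ is a reduced diagram with no caps, no crossings of two propagating strings, and dots only on its cups. It remains to use the identity
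$$\dim_q\mathrm R^\imath\sum_{D,W}q^{\deg D+\deg W}\dim_q\operatorname{Hom}_{\mathfrak U}(Y,\mathsf E_{\mathbf j}\mathsf F_{\mathbf k})=\sum_\epsilon\dim_q\operatorname{Hom}_{\mathfrak A}(Y,\epsilon), \tag{3.2}$$
which is proved in Appendix B. ∎

Put $N_{\mathbf m}=\operatorname{gr}_{\mathsf B_{\mathbf m}}N$. We claim that
$$\mathsf E_iN_{\mathbf m}\subset\operatorname{gr}_{\mathsf E_i}N_{\mathbf m},\qquad \operatorname{gr}_{\mathsf F_i}N_{\mathbf m}\subset\mathsf F_iN_{\mathbf m}. \tag{3.3}$$
By definition $\mathsf E_iN\subset\operatorname{gr}_{\mathsf E_i}N$. Moving $\mathsf E_i$ past $\mathsf B_{\mathbf m}$ with (3.1) gives the first inclusion. It follows that $\mathsf E_{\tau i}\operatorname{gr}_{\mathsf F_i}N_{\mathbf m}\subset\operatorname{gr}_{\mathsf{EF}}N_{\mathbf m}$, and applying $\cap^r$ gives the second.

**Theorem 3.4.** *For every word $\epsilon$, we have $\operatorname{gr}_\epsilon N(\mathbb 1)=\operatorname{Hom}_{\mathfrak A}(-,\epsilon)$. Moreover $\tilde N\cong N$, and both inclusions in (3.3) are equalities.*

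*Proof.* We induct on the length $l$ of $\epsilon$. By Lemma 3.3, it suffices to prove the inclusion $\supset$ for all words of length $l$. This also shows that $\tilde N\cong N$ in length $l$.

Suppose $l(\mathbf m)+1+l(B)<l$. By induction, the two sides of each inclusion in (3.3), evaluated at $B$, have the same leading terms. So they are equal. Combining this with (3.3), Lemma 3.2 applies to $N_{\mathbf m}$ at $B$ whenever $l(\mathbf m)+2+l(B)\le l$.

First let $\epsilon=\mathsf B_{\mathbf m}\mathsf F_{\mathbf k}$. The space $N(B_{\mathbf k})$ contains the identity of $\mathsf F_{\mathbf k}$ and its multiples by $\mathrm R^\imath$. A reduced diagram $\mathbb 1\to B_{\mathbf m}$ is a composite of cups, crossings and dots, passing through words no longer than $\mathbf m$. Applying Lemma 3.2 at each step proves the inclusion for $\epsilon$.

The case $\epsilon=\mathsf E_{\mathbf j}\mathsf B_{\mathbf m}\mathsf F_{\mathbf k}$ follows from $\mathsf E_iN\subset\operatorname{gr}_{\mathsf E_i}N$.

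Every word arises from one of these by the moves $\mathsf{EB}\to\mathsf{BE}$, $\mathsf{BF}\to\mathsf{FB}$ and $\mathsf{EF}\to\mathsf{FE}$. The inclusion survives the first two moves by (3.1), since swaps are invertible. It survives the third by (3.1), (2.4) and the induction hypothesis. ∎

### 3.4. The functor $\Lambda$

**Theorem 3.5.** *There is a graded functor*
$$\Lambda:\mathfrak U^\imath\mathbb 1_{\lambda+\nu}\longrightarrow\operatorname{Add}\big(\mathfrak A_q\mathbb 1_{(\lambda,\nu)}\big)$$
*with $\Lambda(\mathbb 1)=\mathbb 1$, which becomes isomorphic to $V$ in $\mathfrak K$. Each $\Lambda(B_iB)$ has a filtration, natural in $B$, with sections $\mathsf E_i\Lambda(B)$, $\mathsf B_i\Lambda(B)$, $\mathsf F_i\Lambda(B)$ from bottom to top. These filtrations split and satisfy* (T1)–(T4).

Here $\mathfrak A_q$ denotes $\mathfrak A$ with grading shifts adjoined.

*Proof.* For $\mathbf m=m_1\cdots m_l$, put $\mathbf m^*=\tau m_l\cdots\tau m_1$. Let $\Lambda(B)$ consist of those elements $\mathsf B_{\mathbf m^*}Y\to V(B)$ whose mates $Y\to\mathsf B_{\mathbf m}V(B)$ lie in $N_{\mathbf m}(B)$.

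By Theorem 3.4 and Lemma 3.2, the families $N_{\mathbf m}$ are carried to one another by all generators of the first factor. Hence $\Lambda(B)$ is a presheaf on $\mathfrak A\mathbb 1_{(\lambda,\nu)}$, functorially in $B$. Theorem 3.4 shows that $\Lambda(\mathbb 1)$ is represented by $\mathbb 1$.

The middle section of $\Lambda(B_iB)$ is $\mathsf B_i\Lambda(B)$, because $\operatorname{gr}_{\mathsf B_i}N_{\mathbf m}=N_{\mathbf mi}$. The outer sections are given by the equalities (3.3). Thus $\Lambda(B)$ is an iterated extension of representable presheaves. These are projective, so the extensions split.

The resulting map $\Lambda(B)\to V(B)$ in $\mathfrak K$ is unitriangular, hence invertible. The properties (T1)–(T4) are inherited from Lemma 3.1. ∎

## 4. Tensor products of 2-representations

### 4.1. Definition

An *exact 2-representation* $\mathcal R$ is an extension-closed, idempotent complete subcategory of an abelian category. The 2-category must act on the abelian category by exact functors preserving $\mathcal R$, and objects of $\mathcal R$ are finite sums of weight objects. We argue with elements in the abelian category in the usual way.

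For additive 2-representations $\mathcal M$ of $\mathfrak U^\imath$ and $\mathcal W$ of $\mathfrak U$, let $\mathcal M\boxtimes\mathcal W$ be the additive Karoubi envelope of their product over $\Bbbk$. Embedded in its category of presheaves, it is an exact 2-representation of $\mathfrak A$.

**Definition 4.1.** Let $\mathcal R$ be an exact 2-representation of $\mathfrak A$. An object of $\mathcal R^\otimes$ of iweight $\kappa$ consists of:

- a graded functor $L:\mathfrak U^\imath\mathbb 1_\kappa\to\mathcal R$, such that $\lambda+\nu$ is the target of $B$ for every weight $(\lambda,\nu)$ of $L(B)$;
- a three-step filtration of each $L(B_iB)$, with isomorphisms of its sections with $\mathsf E_iL(B)$, $\mathsf B_iL(B)$, $\mathsf F_iL(B)$ from bottom to top, all natural in $B$.

Iterating the filtrations gives a meaning to $z\le\epsilon$ and to the leading term $z_\epsilon$. We require (T1)–(T4) to hold.

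A morphism is a natural transformation $f$ which preserves the filtrations and induces $\mathsf E_if,\mathsf B_if,\mathsf F_if$ on the sections. The 2-category $\mathfrak U^\imath$ acts by $(BL)(B')=L(B'B)$. Finally, put
$$\mathcal M\otimes\mathcal W=(\mathcal M\boxtimes\mathcal W)^\otimes.$$

**Lemma 4.2.** *The pointwise exact sequences make $\mathcal R^\otimes$ an exact category, on which $\mathfrak U^\imath$ acts by exact functors. A morphism is an admissible monomorphism or epimorphism if and only if its value at $\mathbb 1$ is one.*

*Proof.* Suppose that $f_{\mathbb 1}$ is an admissible monomorphism or epimorphism. By induction on length, so is every $f_B$, and the pointwise cokernel or kernel has filtrations with the required sections. The axioms clearly pass to kernels, and (T1)–(T3) pass to cokernels.

To check (T4) in a quotient $L/L'$, lift $z$ and $p$ to $L$. The lift of $w$ has leading term in $\mathsf{FE}L'(B)$. By (2.4), we can remove this term by altering the lifts by elements of $L'$, as in the proof of Lemma 3.2. Then (T4) for $L$ applies.

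Pullbacks of admissible epimorphisms and pushouts of admissible monomorphisms are kernels and cokernels of this kind. The axioms of an exact category follow. ∎

### 4.2. Standard objects

For $v\in\mathcal R$ of weight $(\lambda,\nu)$, define
$$\operatorname{St}(v)(B)=\Lambda(B)v.$$
This is an object of $\mathcal R^\otimes$. Indeed, (T1)–(T3) are identities between morphisms of $\mathfrak A$. The pairs $(z,p)$ in (T4), with $p$ of degree at most any given large bound, form the kernel of a split epimorphism by (2.4). So (T4) also survives evaluation on $v$.

The functor $\operatorname{St}$ is exact, and $\operatorname{St}(v)(\mathbb 1)=v$. We order the weights $\nu$ by dominance.

**Lemma 4.3.** *Let $v$ have weight $(\lambda,\nu)$, and let $L\in\mathcal R^\otimes$. Morphisms $\operatorname{St}(v)\to L$ correspond bijectively to families*
$$f_{\mathbf k}:\mathsf F_{\mathbf k}v\to L(B_{\mathbf k})$$
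*which intertwine dots and crossings, are killed by caps, and satisfy $(f_{i\mathbf k})_{\mathsf F_i}=\mathsf F_if_{\mathbf k}$.*

*If $L(\mathbb 1)$ has no weight $(\lambda',\nu')$ with $\nu'<\nu$, then $\operatorname{Hom}(\operatorname{St}(v),L)=\operatorname{Hom}(v,L(\mathbb 1))$.*

*Proof.* A morphism gives such a family by restriction to the summands $\mathsf F_{\mathbf k}\subset\Lambda(B_{\mathbf k})$.

Conversely, given a family, send $\phi\otimes y$ to the composite
$$Yv\xrightarrow{y}\mathsf E_{\mathbf j}\mathsf F_{\mathbf k}v\xrightarrow{f_{\mathbf k}}\mathsf E_{\mathbf j}L(B_{\mathbf k})\hookrightarrow L(B_{\mathbf j}B_{\mathbf k})\xrightarrow{\phi}L(B).$$
The relations (N1)–(N3) hold by (T1)–(T3) and the assumptions on the family. Since $\tilde N\cong N$, we obtain $\theta_\varnothing:N(B)\to\operatorname{Hom}(-v,L(B))$.

We now construct inductively maps
$$\theta_{\mathbf m}:N_{\mathbf m}(B)\to\operatorname{Hom}(-v,\mathsf B_{\mathbf m}L(B)),$$
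natural in $B$ and commuting with the inclusions of the sections $\mathsf E_i$. By (T3), the projection to $\mathsf F_i$ is the mate of the inclusion of $\mathsf E_{\tau i}$ followed by a cap. So $\theta_{\mathbf m}$ commutes with these projections too. It therefore preserves the filtrations, and induces $\theta_{\mathbf mi}$ on the middle sections. This map again commutes with the inclusions, by (T2) for $\mathsf{EB}$.

The proof of Lemma 3.2 expresses $\cup',\psi',\cap'$ by the formulas of (T4), and these formulas hold in $L$. Hence the maps $\theta_{\mathbf m}$ intertwine $\cup',\psi',\cap'$. By (T1), they also intertwine dots and bubbles. Taking mates, they assemble into a map of presheaves $\Lambda(B)\to\operatorname{Hom}(-v,L(B))$ on $\mathfrak A$.

By the Yoneda lemma this is a morphism $\Lambda(B)v\to L(B)$. It respects the filtrations and their sections by construction. Any morphism restricting to the given family must induce the same $\theta_{\mathbf m}$, which proves uniqueness.

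For the last statement, let $|\mathbf k|$ be the sum of the simple roots indexed by $\mathbf k$. In the weight $(\lambda,\nu-|\mathbf k|)$, the only non-zero section of $L(B_{\mathbf k})$ is $\mathsf F_{\mathbf k}L(\mathbb 1)$, and $L(B)$ vanishes for shorter $B$. So any $f_\varnothing$ extends uniquely to a family of the required kind. ∎

### 4.3. Main theorem

**Theorem 4.4.** *Let $\mathcal R$ be any exact 2-representation of $\mathfrak U^\imath\boxtimes\mathfrak U$. Let $v,w\in\mathcal R$ have weights $(\lambda,\nu)$ and $(\lambda',\nu')$.*

1. *For $n=0,1$, the space $\operatorname{Ext}^n(\operatorname{St}v,\operatorname{St}w)$ vanishes unless $\nu'\le\nu$. If $\nu'=\nu$, it equals $\operatorname{Ext}^n_{\mathcal R}(v,w)$.*
2. *Every $L\in\mathcal R^\otimes$ has a finite filtration whose sections are the standard objects on the weight components of $L(\mathbb 1)$. Smaller weights $\nu$ occur lower in the filtration.*
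3. *The object $B_i\operatorname{St}(v)$ has a filtration with sections $\operatorname{St}(\mathsf F_iv)$, $\operatorname{St}(\mathsf B_iv)$, $\operatorname{St}(\mathsf E_iv)$, from bottom to top.*
4. *The functor $\operatorname{St}$ induces an isomorphism $K_0(\mathcal R)\cong K_0(\mathcal R^\otimes)$, under which $B_i$ acts as $\Delta(b_i)$.*
5. *Let $\mathcal T$ be an exact category on which $\mathfrak U^\imath$ acts by exact functors. Exact equivariant functors $\mathcal T\to\mathcal R^\otimes$ are equivalent to exact functors $\Phi:\mathcal T\to\mathcal R$, compatible with iweights, equipped with natural filtrations of $\Phi B_i$ which have sections $\mathsf E_i\Phi,\mathsf B_i\Phi,\mathsf F_i\Phi$ and satisfy* (T1)–(T4).

*The construction is functorial for exact equivariant functors in $\mathcal R$.*

*Proof.* (1) The case $n=0$ is in Lemma 4.3. Let $L$ be an extension of $\operatorname{St}v$ by $\operatorname{St}w$. If $\nu'\not\le\nu$, then $L(\mathbb 1)=v\oplus w$. By Lemma 4.3 the inclusion of $v$ lifts, and the lift is a splitting. If $\nu'=\nu$, then Lemmas 4.2 and 4.3 give $\operatorname{St}(L(\mathbb 1))\cong L$, as extensions.

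(2) Let $v$ be a weight component of $L(\mathbb 1)$ with $\nu$ minimal. Its inclusion lifts to $\operatorname{St}(v)\to L$, which is an admissible monomorphism by Lemma 4.2. Apply induction to the cokernel.

(3) The value of $B_i\operatorname{St}(v)$ at $\mathbb 1$ is $\Lambda(B_i)v=\mathsf F_iv\oplus\mathsf B_iv\oplus\mathsf E_iv$. The second weights of these summands are $\nu-\alpha_i<\nu<\nu+\alpha_{\tau i}$. Now apply (2).

(4) By (2), the inverse is $[L]\mapsto[L(\mathbb 1)]$. The shifts in §2.2 are those of (1.1).

(5) Given $\Phi$, send $T\in\mathcal T$ to the functor $B\mapsto\Phi(BT)$. The inverse construction is evaluation at $\mathbb 1$.

An exact equivariant functor acts pointwise on $\mathcal R^\otimes$. It preserves the axioms, since they assert the vanishing of certain morphisms on kernels of admissible epimorphisms. ∎

## 5. Additive models and special cases

### 5.1. Projective objects

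Call an additive, idempotent complete 2-representation *finite* if its morphism spaces are finite-dimensional and each weight category has finitely many indecomposables up to shift. Call $\mathcal W$ *bounded below* if only finitely many of its weights lie below any given one. In finite type, this includes every 2-representation with finitely many weights.

**Theorem 5.1.** *Suppose that $\mathcal M$ and $\mathcal W$ are finite, and that $\mathcal W$ is bounded below. Then $\mathcal M\otimes\mathcal W$ has enough projectives. They form an additive 2-representation $\mathcal P$ of $\mathfrak U^\imath$ with finite-dimensional morphism spaces, and*
$$K_0(\mathcal P)\cong K_0(\mathcal M)\otimes_{\mathbb Z[q,q^{-1}]}K_0(\mathcal W),$$
*with $b_i$ acting through $\Delta$. The category $\mathcal M\otimes\mathcal W$ embeds fully, exactly and equivariantly in the abelian 2-representation of presheaves on $\mathcal P$.*

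*Proof.* For fixed $v$, only finitely many of the objects $\mathsf F_{\mathbf k}v$ are non-zero. So Lemma 4.3 presents $\operatorname{Hom}(\operatorname{St}v,L)$ as the kernel of a natural map $d_L:C^0(L)\to C^1(L)$, where each $C^n(L)$ is a finite sum of morphism spaces in $\mathcal M\boxtimes\mathcal W$.

Both $C^n$ are exact in $L$, since exact sequences split pointwise. The snake lemma therefore embeds $\operatorname{Ext}^1(\operatorname{St}v,L)$ in $\operatorname{coker}d_L$. By Theorem 4.4(2), all spaces $\operatorname{Hom}$ and $\operatorname{Ext}^1$ in $\mathcal M\otimes\mathcal W$ are finite-dimensional.

We now follow the method of Dlab and Ringel [DR]. Start with $P=\operatorname{St}(v)$, and run through the finitely many weights $\nu'<\nu$ in decreasing order. At the step $\nu'$, replace $P$ by its universal extension by standard objects of that weight. By Theorem 4.4(1), this kills $\operatorname{Ext}^1(P,\operatorname{St}w)$ for $w$ of weight $\nu'$, and creates no extensions at weights which are not below $\nu'$.

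We end with a projective object $P$ and an admissible epimorphism $P\to\operatorname{St}(v)$ whose kernel involves only smaller weights. By induction, every object has a finite projective resolution. Hence $K_0(\mathcal P)=K_0(\mathcal M\otimes\mathcal W)$, which is computed by Theorem 4.4(4).

Each $B_i$ has an exact right adjoint, so it preserves $\mathcal P$. The embedding is the restricted Yoneda functor. ∎

We do not claim that standardization extends to an exact functor on the abelian category, which is one of the requirements of [LW].

### 5.2. Example: restriction

The trivial 2-representation of $\mathfrak U$ is the category of finite-dimensional graded vector spaces, placed in weight $0$. All strings act on it by zero, so $\Xi^\imath$ makes it a 2-representation of $\mathfrak U^\imath$. Taking this as $\mathcal M$ gives $\mathsf B_i=0$.

**Corollary 5.2.** *Every exact 2-representation $\mathcal W$ of $\mathfrak U$ has a functorial restriction to an exact category with an action of $\mathfrak U^\imath$. It is stratified by the weight categories of $\mathcal W$, and there are exact sequences*
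$$0\to\operatorname{St}(F_iv)\to B_i\operatorname{St}(v)\to\operatorname{St}\big(q^{\varsigma_i-h_i(\nu)}E_{\tau i}v\big)\to0$$
*for $v$ of weight $\nu$. Its Grothendieck group is the restriction of $K_0(\mathcal W)$ along $b_i\mapsto f_i+q^{\varsigma_i}e_{\tau i}k_i^{-1}$.*

### 5.3. Example: diagonal type

By [BWW, Theorem 3.11], $\mathfrak U$ is itself a 2-iquantum group. The ambient 2-quantum group consists of two commuting copies of $\mathfrak U$, up to the isomorphisms in the proof of [BWW, Theorem 4.2]. Take $\mathcal M=\mathcal V_1$, and let the two copies act on the trivial 2-representation and on $\mathcal V_2$. Then (1.1) becomes Lusztig's comultiplication.

**Corollary 5.3.** *Any two additive 2-representations $\mathcal V_1,\mathcal V_2$ of $\mathfrak U$ have a functorial tensor product. It is an exact category with an action of $\mathfrak U$, stratified by the weight categories of $\mathcal V_1\boxtimes\mathcal V_2$. Up to the shifts in $\Delta$, there are exact sequences*
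$$0\to\operatorname{St}(E_iv_1\boxtimes v_2)\to E_i\operatorname{St}(v_1\boxtimes v_2)\to\operatorname{St}(v_1\boxtimes E_iv_2)\to0,$$
$$0\to\operatorname{St}(v_1\boxtimes F_iv_2)\to F_i\operatorname{St}(v_1\boxtimes v_2)\to\operatorname{St}(F_iv_1\boxtimes v_2)\to0.$$
*If both factors are finite and $\mathcal V_2$ is bounded below, Theorem 5.1 gives additive and abelian models.*

These are the sequences asked for in [LW, §3.2], with the factors in the opposite order.

## Appendix A. Proof of Proposition 2.1

We first recall what we need from [BWW, Theorems 4.1 and 4.2].

The 2-functor $\Xi^\imath$ sends $B_j$ to $E_{\tau j}\oplus F_j$. Let $z_j$ be the clockwise internal bubble on $E_{\tau j}$. It is a unit times $x^{\varsigma_j}$ times the value of the bubble series of color $j$ at $u=-x$. The cap has entries $\cap^r$ and $\cap^lz_j$, and the cup has entries $\cup^r$ and $z_j^{-1}\cup^l$. In four entries of the crossing, both strings keep their orientations. These are unit multiples of the upward crossing, the downward crossing, $\sigma$, and the leftward crossing conjugated by $z_j$. The coefficient of $\sigma$ is $-1$ if $i=\tau j$.

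The 2-functor $\Xi$ splits each string into a $+$ string and a $-$ string. It is diagonal on dots, cups and caps, and multiplicative on bubble series.

- On $-$ strings, it leaves $\cup^r$, $\cap^r$ and the upward crossing unchanged. By rotation, it also leaves $\sigma$ and the downward crossing unchanged.
- On $+$ strings, it leaves $\cup^l$, $\cap^l$ and the upward crossing unchanged. By rotation, it also leaves the leftward and downward crossings unchanged.
- On $+$ strings, it sends $\cap^r\mapsto\cap^r\beta_j(t)$ and $\cup^r\mapsto\beta_j(s)^{-1}\cup^r$. By rotation, $\sigma\mapsto\beta_j(s)^{-1}\sigma\beta_j(t)$.
- The entry $E_i^-E_j^+\to E_j^+E_i^-$ of the upward crossing is $(-1)^{\delta_{i,j}}$ times the swap. The entry $E_i^-F_j^+\to F_j^+E_i^-$ of $\sigma$ is $r_{j,i}^{-1}$ times the swap.

We have $\mathsf E_i=E^-_{\tau i}$, $\mathsf B_i=E^+_{\tau i}\oplus F^+_i$ and $\mathsf F_i=F^-_i$, with the shifts of §2.2. Part (1) is immediate, as is part (3) for $\mathsf{EE}$, $\mathsf{EF}$ and $\mathsf{FF}$.

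On a $+$ string, $\Xi$ sends $z_j$ to $z_j\beta_j(-x)$, and $-x$ is the dot of $\mathsf B_j$ on this summand. This gives (2) for $\Xi\Xi^\imath$, with $g_j=1$.

For (4), again with $g_j=1$, we compare entries between the summands of $\mathsf{BB}$.

- If the $j$ string changes orientation, then $s-t$ is invertible. Both sides solve the equation obtained from (2.1) and (2), so they agree.
- If both strings point up, or both point down, both sides equal the entry of $\psi'$.
- In the two sideways entries, the left side is the entry of $\beta_j(s)^{-1}\psi'\beta_j(t)$. This equals the right side by (2.1) for $\psi'$.

The entry $\mathsf E_i\mathsf B_j\to\mathsf B_j\mathsf E_i$ is a unit multiple of the swap on each summand of $\mathsf B_j$. Let $\kappa_{i,j}$ be the unit on $E^+_{\tau j}$ divided by the unit on $F^+_j$. The coefficients in [BWW, Theorem 4.1] give
$$\kappa_{i,j}=\begin{cases}r_{\tau j,\tau i}\,r_{j,\tau i}&\text{if }j\notin\{i,\tau i\},\\ -\operatorname{sgn}(i)&\text{if }j\in\{i,\tau i\}\text{ and }i\ne\tau i,\\ -1&\text{if }j=i=\tau i.\end{cases}$$
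In all cases $\kappa_{i,j}=\kappa_{i,\tau j}$. The simple roots are independent and $\Bbbk^\times$ is divisible, so there are homomorphisms $g_j=g_{\tau j}$ with $g_j(\alpha_{\tau i})=\kappa_{i,j}^{-1}$.

Define $V$ by conjugating $\Xi\Xi^\imath$ with the scalar $g_j(\nu)$ on each summand $E^+_{\tau j}$. This equalizes the two units. It replaces $\beta_j$ by $\gamma_j$ in (2), and does not affect the other entries computed above.

Finally, the entry $\mathsf{BF}\to\mathsf{FB}$ is a unit multiple of the rotation of the entry $\mathsf{EB}\to\mathsf{BE}$ by $\cup^r$ and $\cap^r$. So it too is a unit multiple of the swap. ∎

## Appendix B. Proof of (3.2)

We compute in split Grothendieck groups, with scalars extended to $\mathbb Z((q))$. On the weight $(\lambda,\nu)$, put
$$c_i=\frac{q^{1+\varsigma_i-\lambda_i-h_i(\nu)+h_{\tau i}(\nu)}}{1-q^2},\qquad c_i'=\frac{q^{1+\varsigma_i-\lambda_i-h_i(\nu)-h_{\tau i}(\nu)}}{1-q^2}.$$
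These count the dotted cups $\mathbb 1\to B_{\tau i}B_i$ at the iweight $\lambda+\nu$, and the dotted cups $\mathbb 1\to\mathsf B_{\tau i}\mathsf B_i$, respectively. From §2.2 and the commutator relation for $e_j,f_j$, we get
$$\mathsf B_j\mathsf E_i=q^{-a_{i,j}}\mathsf E_i\mathsf B_j,\qquad \mathsf F_j\mathsf B_i=q^{-a_{i,j}}\mathsf B_i\mathsf F_j,\qquad \mathsf F_j\mathsf E_i=q^{-a_{i,j}}\mathsf E_i\mathsf F_j+\delta_{i,\tau j}(c_i-c_i'),$$
$$\mathsf E_mc_i=q^{a_{\tau i,m}-a_{i,m}}c_i\mathsf E_m,\qquad \mathsf E_mc_i'=q^{a_{\tau i,m}+a_{i,m}}c_i'\mathsf E_m.$$

Write $\mathbf i\setminus r$ for the word $\mathbf i$ with its $r$th letter deleted. Define elements $\delta_{\mathbf i}$ recursively by $\delta_\varnothing=1$ and
$$\mathsf B_j\delta_{\mathbf i}=\delta_{j\mathbf i}+\sum_{r:\,i_r=\tau j}q^{-\sum_{n<r}a_{i_r,i_n}}\,c'_{\tau j}\,\delta_{\mathbf i\setminus r}. \tag{B.1}$$
Up to a shift, these are the standardized monomials of [BWW, §5.4]. Sorting cup diagrams according to their leftmost endpoint gives $\mathsf B_{\mathbf i}=\sum_Dq^{\deg D}\delta_{\mathbf m}$, summed over the cup diagrams $D:\mathsf B_{\mathbf m}\to\mathsf B_{\mathbf i}$ of the first factor. By the basis theorem and induction, $\dim_q\operatorname{Hom}(Y,G\delta_{\mathbf m}G')=0$ for $\mathbf m\ne\varnothing$ and any $G,G'$ in the second factor.

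Put
$$Z_{\mathbf i}=\sum_\epsilon q^{\operatorname{inv}\epsilon}\,\mathsf E_{\mathbf j}\delta_{\mathbf m}\mathsf F_{\mathbf k},\qquad \operatorname{inv}\epsilon=-\sum_{n<n',\ \epsilon_n>\epsilon_{n'}}a_{i_n,i_{n'}}.$$
Here $\mathbf j,\mathbf m,\mathbf k$ are the subwords of $\mathbf i$ at which $\epsilon$ has the letters $\mathsf E,\mathsf B,\mathsf F$. We claim that
$$(\mathsf E_j+\mathsf B_j+\mathsf F_j)Z_{\mathbf i}=Z_{j\mathbf i}+\sum_{r:\,i_r=\tau j}q^{-\sum_{n<r}a_{i_r,i_n}}\,c_{\tau j}\,Z_{\mathbf i\setminus r}. \tag{B.2}$$

Moving the new letter into its block gives $Z_{j\mathbf i}$, plus terms in which the new letter is contracted with some $i_r=i=\tau j$. Fix $r$ and the letters $\epsilon_n$ for $n\ne r$. Set
$$A=\sum_{n<r,\ \epsilon_n=\mathsf E}a_{i,i_n},\qquad A'=\sum_{n<r,\ \epsilon_n\ne\mathsf E}a_{i,i_n}.$$
After all scalars are moved to the far left, the corresponding term of $Z_{\mathbf i\setminus r}$ appears with two contributions:

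- Contracting $\mathsf F_j$ with $\epsilon_r=\mathsf E$ gives $q^{-A-A'}c_i-q^{A-A'}c_i'$.
- Contracting $\mathsf B_j$ with $\epsilon_r=\mathsf B$, by (B.1), gives $q^{A-A'}c_i'$.

Their sum is $q^{-A-A'}c_i$, which proves (B.2).

The recursion (B.2) is (B.1) with $c$ in place of $c'$. Hence
$$\sum_\epsilon\epsilon=\prod_n(\mathsf E_{i_n}+\mathsf B_{i_n}+\mathsf F_{i_n})=\sum_Dq^{\deg D}Z_{\mathbf m},$$
now summed over the cup diagrams $D:B_{\mathbf m}\to B_{\mathbf i}$ at the iweight $\lambda+\nu$. Apply $\dim_q\operatorname{Hom}_{\mathfrak A}(Y,-)$. Only the terms of $Z_{\mathbf m}$ with no letter $\mathsf B$ survive. They correspond to the shuffles $W$, with $\operatorname{inv}\epsilon=\deg W$, and this gives (3.2). ∎

## References

[BSW] J. Brundan, A. Savage and B. Webster, *The degenerate Heisenberg category and its Grothendieck ring*, Ann. Sci. Éc. Norm. Supér. 56 (2023).

[BWW] J. Brundan, W. Wang and B. Webster, *Categorification of quasi-split iquantum groups*, arXiv preprint, May 2025.

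[CF] L. Crane and I. Frenkel, *Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases*, J. Math. Phys. 35 (1994).

[DR] V. Dlab and C. M. Ringel, *The module theoretical approach to quasi-hereditary algebras*, London Math. Soc. Lecture Note Ser. 168 (1992).

[ER] M. Ebert and R. Rouquier, *Higher tensor product for $\mathfrak{sl}_2$ and Webster algebras*, preprint, 2025.

[KL] M. Khovanov and A. Lauda, *A categorification of quantum $\mathfrak{sl}(n)$*, Quantum Topol. 1 (2010).

[LW] I. Losev and B. Webster, *On uniqueness of tensor products of irreducible categorifications*, Selecta Math. 21 (2015); arXiv:1303.1336.

[M] M. McMillan, *A tensor 2-product of 2-representations of $\mathfrak{sl}_2^+$*, arXiv:2209.06782.

[MT] V. Miemietz and F. Torzewska, *Tensor products of 2-representations*, arXiv:2610.38460.

[R] R. Rouquier, *2-Kac-Moody algebras*, arXiv:0812.5023.

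[W1] B. Webster, *Knot invariants and higher representation theory*, Mem. Amer. Math. Soc. 250 (2017); arXiv:1309.3796.

[W2] B. Webster, *Unfurling Khovanov-Lauda-Rouquier algebras*, arXiv:1603.06311.
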